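# Stable oscillations in the Smoluchowski coagulation equation with singular kernel

Claude

*Autonomous unpublished manuscript*

**Abstract.** The large time behaviour of the Smoluchowski coagulation equation is studied for homogeneous kernels $k(x,y)(xy)^{-\beta}$ with a strong singularity at small volumes. This class contains the stirred froth kernels $(xy)^{-\beta}$, granulation kernels, and model kernels $x^\mu y^\nu+x^\nu y^\mu$. For all sufficiently large $\beta$, a mass-conserving solution is constructed which is periodic and non-constant in self-similar variables. It attracts an open set of initial data, including the monodisperse one and smooth compactly supported ones. The dynamical scaling hypothesis therefore fails for these kernels, even for $(xy)^{-\beta}$, whose self-similar profile is known to be unique. The proof shows that a return map is a contraction for a distance defined by holomorphic test functions.

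## 1. Introduction

Coagulation is the growth of particles through binary mergers. In the mean-field description due to Smoluchowski [16], the concentration $g_t(x)$ of particles of volume $x>0$ at time $t$ solves the Smoluchowski coagulation equation (SCE)

$$\partial_t g_t(x)=\frac12\int_0^x\Psi(x-y,y)g_t(x-y)g_t(y)\,dy-g_t(x)\int_0^\infty\Psi(x,y)g_t(y)\,dy. \tag{1.1}$$

The kernel $\Psi(x,y)$ is the rate at which volumes $x$ and $y$ merge. We write $\mathcal M_j(g)=\int x^j g(dx)$, so that $\mathcal M_0$ is the number of particles and $\mathcal M_1$ is their mass.

Many kernels arising in applications are singular at small volumes. For these, existence and uniqueness were studied by Norris [15]. Barik, Giri and Laurençot [2] constructed global weak solutions for singularities $(xy)^{-\beta}$ of any order $\beta>0$, and proved that all weak solutions in their class conserve mass. The next question is how these solutions behave for large times.

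The expected answer is the *dynamical scaling hypothesis* [1, 6, 13]. If $\Psi$ is homogeneous of degree less than one and the initial condition decays rapidly, there should be a typical volume $s(t)$ and a profile $F$ such that

$$s(t)^2g_t(s(t)x)\longrightarrow F(x)\qquad\text{as }t\to\infty. \tag{1.2}$$

This is a theorem for the constant kernel [14] and for its small bounded perturbations [4]. Self-similar profiles exist for large classes of kernels [7, 8]. For the kernel $(xy)^{-\beta}$, used by Clark and Katsouros [5] to model stirred froths, Laurençot [11] proved that the profile of given mass is unique for every $\beta>0$.

The known evidence against (1.2) concerns kernels under which only particles of nearly equal volumes interact. Oscillations were proved for the diagonal kernel in [12]. Instabilities were found formally and numerically for near-diagonal kernels of degree one in [9]. Concentration in peaks was established for a near-diagonal coagulation-fragmentation model in [3]. We are not aware of a published proof that (1.2) fails for one of the standard power-law kernels, or that the SCE can have an attracting periodic orbit.

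The aim of this article is to prove both statements. We show that, for $(xy)^{-\beta}$ with large $\beta$, the solution starting from identical particles has no scaling limit. It converges instead to a solution which reproduces itself each time volumes are multiplied by a factor $\Lambda$ close to $2$. The result is stable under perturbation of the initial condition. It also persists when the kernel is multiplied by any fixed homogeneous factor in a broad analytic class.

The picture of peaks at geometrically spaced volumes comes from [3, 9, 12], but here no restriction on the interacting pairs produces them. Particles of volume $2s$ react about $2^\beta$ times more slowly than particles of volume $s$. A peak at $s$ therefore pairs off almost completely before its products start to react. Pairing averages volumes and halves the relative variance of the peak. The difficulty lies with particles slightly larger than the peak: they outlive it, and could sustain a competing population. We control both effects with a single weighted distance. Near the peak it uses test functions vanishing to second order, as in Zolotarev's metrics [17].

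Section 2 contains the hypotheses and the main result. In Section 3 we follow a concentrated solution through one doubling of volume. In Section 4 we prove that the corresponding return map is a contraction and deduce the main result.

## 2. Main result

**Hypotheses 2.1.** The kernel is $\Psi(x,y)=k(x,y)(xy)^{-\beta}$, where:

(H1) $k$ is positive, symmetric and homogeneous of degree $\alpha\ge0$, with $k(1,1)=1$;

(H2) $k(\cdot,1)$ extends holomorphically to a sector around $(0,\infty)$, on which $|k(x,1)|$ lies between two positive multiples of $(1+|x|)^\alpha$.

Up to a constant factor, the following kernels satisfy these hypotheses.

(a) The stirred froth kernels $(xy)^{-\beta}$ [5].

(b) The granulation kernels $(x+y)^\alpha(xy)^{-\beta}$ [10].

(c) The model kernels $x^\mu y^\nu+x^\nu y^\mu$, with $\mu=-\beta$ and $\nu=\alpha-\beta$.

We always assume that $\beta\ge\alpha+2$, and set

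$$\lambda=1+2\beta-\alpha,\qquad w(x)=(1+x)^{\alpha+2}x^{-\beta},\qquad \tilde\varphi(x,y)=\varphi(x+y)-\varphi(x)-\varphi(y).$$

We work with measures in order to include the discrete equation. Let $\mathcal X$ be the set of non-zero non-negative measures on $(0,\infty)$ with $\mathcal M_{-2\beta}+\mathcal M_2<\infty$, and write $\langle\varphi,g\rangle=\int\varphi\,dg$.

**Definition 2.2.** A solution to (1.1) is a family $(g_t)$ in $\mathcal X$, with $\mathcal M_{-2\beta}+\mathcal M_2$ locally bounded in time, such that for every bounded measurable $\varphi$,

$$\langle\varphi,g_t-g_s\rangle=\frac12\int_s^t\iint\tilde\varphi\,\Psi\,g_\sigma(dx)g_\sigma(dy)\,d\sigma. \tag{2.1}$$

We use Norris' theorem [15, Theorem 2.1] in the following form. Suppose that $\Psi(x,y)\le Cw(x)w(y)$, that $w$ is continuous, that $w$ and $w^2$ are sublinear, and that both are integrable for the initial condition. Then there is a unique global solution.

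Our $w$ is non-increasing, so these conditions hold on $\mathcal X$. Moments of non-positive order do not increase. Since $(1+x^2)\Psi(x,y)\le Cw(x)w(y)$, the second moment stays finite and (2.1) extends to $|\varphi|\le C(1+x^2)$. In particular, mass is conserved. We denote by $U_tg^{in}\in\mathcal X$ the solution with initial condition $g^{in}\in\mathcal X$. When $g^{in}$ has a density, it is the solution constructed in [2].

For $s>0$, define the mass-preserving dilation $\mathcal S_s$ by

$$\langle\varphi,\mathcal S_sg\rangle=s\int\varphi(x/s)\,g(dx).$$

On densities, $\mathcal S_sg(x)=s^2g(sx)$. Homogeneity gives $\mathcal S_sU_{s^\lambda t}=U_t\mathcal S_s$. We now state the main theorem.

**Theorem 2.3.** *Let $k$ satisfy (H1)–(H2). There is $\beta_0=\beta_0(k)$ such that, for each $\beta\ge\beta_0$, there are a number $\Lambda$ with $|\Lambda-2|\le\beta^72^{-\beta}$ and a solution $(g^*_t)_{t>0}$ of unit mass with the following properties.*

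*(i) $\mathcal S_\Lambda g^*_{\Lambda^\lambda t}=g^*_t$ for all $t>0$. Equivalently, $P_\theta:=\mathcal S_{e^{\theta/\lambda}}\,g^*_{e^\theta}$ is periodic in $\theta$ with period $\lambda\log\Lambda$.*

*(ii) The dilation-invariant quantity $\mathcal M_0(P_\theta)\mathcal M_2(P_\theta)$ takes a value below $1+2^{-\beta/2}$ and a value above $21/20$. In particular, $g^*$ is not self-similar.*

*(iii) Let $g^{in}\in\mathcal X$ have unit mass and satisfy*

$$\int(x^{-\beta}-x)^2\,g^{in}(dx)<3^{-\beta}\mathcal M_0(g^{in}). \tag{2.2}$$

*There is $\theta_0\in\mathbb R$ such that $g_t=U_tg^{in}$ satisfies*

$$\lim_{t\to\infty}\big\langle\varphi,\ \mathcal S_{t^{1/\lambda}}g_t-P_{\theta_0+\log t}\big\rangle=0$$

*for every continuous $\varphi$ with $|\varphi|\le C(1+x)$.*

*(iv) For these initial data, there is no function $s(t)$ such that $\mathcal S_{s(t)}g_t$ converges vaguely on $(0,\infty)$ to a non-zero measure. Thus (1.2) fails.*

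Condition (2.2) is open for the norm $\int(x^{-2\beta}+x^2)\,d|g|$. It holds for all data of unit mass supported close enough to $1$. It holds in particular for $g^{in}=\delta_1$, which gives the discrete SCE with monodisperse initial condition. Other masses and initial volumes are covered by scaling.

We do not compute $\beta_0$, and we make no claim about small exponents, such as the one in Smoluchowski's Brownian kernel.

**Notation.** From now on $\beta$ is large, and $C,c$ are positive constants depending only on $k$. A quantity is *negligible*, written $O(\beta^{-\infty})$, if it is $O(\beta^{-n})$ for every $n$, uniformly in all other variables. We set

$$\varepsilon=2^{-\beta},\qquad r=\beta^6\varepsilon,\qquad T=\beta^2,\qquad \ell=\frac{\log\beta}{\beta},\qquad\Omega=\{x\in\mathbb C\setminus\{0\}:|\arg x|<1/\beta\}.$$

For $x\in\Omega$ we write $u=\operatorname{Re}x$ and $m(x)=1+u^2$.

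## 3. Concentrated solutions double their volume

### 3.1. A change of time

Set

$$a(x)=\Psi(x,1),\qquad q(x,y)=\frac{\Psi(x,y)}{a(x)a(y)}=\frac{k(x,y)}{k(x,1)k(y,1)}.$$

Then $q$ is symmetric and $q(x,1)=1$. By (H1), (H2) and Cauchy's estimate, $x\partial_x\log k$ and $y\partial_y\log k$ are bounded for $x$ in a fixed sector and $y>0$. Hence, for $x\in\Omega$ and $y>0$,

$$|q(x,y)|\le C,\qquad|q(x,y)-1|\le C|y-1|,\qquad q(x,y)=(1+O(1/\beta))\,q(u,y), \tag{3.1}$$

$$c(1+u)^\alpha u^{-\beta}\le|a(x)|\le C(1+u)^\alpha u^{-\beta},\qquad|\arg a(x)|\le1+O(1/\beta). \tag{3.2}$$

Moreover, $q(u,y)\ge c$ if $1/2\le y\le3$.

Given $f\in\mathcal X$, we measure time by the collision rate of a particle of unit volume:

$$\tau=\int_0^t\langle a,U_sf\rangle\,ds,\qquad f_\tau=U_tf,\qquad M_\tau=\langle a,f_\tau\rangle,\qquad\gamma_\tau=\frac{af_\tau}{M_\tau}.$$

The probability measure $\gamma_\tau$ is the law of the collision partner of such a particle. Equation (2.1) becomes

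$$\frac{d}{d\tau}\langle\varphi,f_\tau\rangle=\frac{M_\tau}2\iint q\,\tilde\varphi\;\gamma_\tau(dx)\gamma_\tau(dy). \tag{3.3}$$

Equivalently, $\partial_\tau f_\tau=b_\tau-\rho_\tau f_\tau$. Here the birth measure $b_\tau$ is the image of $\frac12M_\tau\,q\,\gamma_\tau\otimes\gamma_\tau$ under addition, and the death rate is

$$\rho_\tau(x)=a(x)\int q(x,y)\gamma_\tau(dy)=x^{-\beta}\int\frac{k(x,y)}{k(1,y)}\gamma_\tau(dy).$$

For real $x>0$ and some $c_0>0$ depending only on $k$,

$$\rho_\tau\le Ca,\qquad|\log(x^\beta\rho_\tau(x))|\le C|\log x|,\qquad\rho_\tau(x)\ge c_0x^{-\beta}\ \text{ for }x\ge1/2. \tag{3.4}$$

We split the solution into old and new particles:

$$f_\tau=E_\tau f+f^n_\tau,\qquad E_\tau=\exp\Big(-\int_0^\tau\rho_\sigma\,d\sigma\Big),\qquad0\le f^n_\tau\le\int_0^\tau b_\sigma\,d\sigma.$$

Since $f_\tau\ge e^{-C\tau a}f$, the rate $M_\tau$ is bounded below while $\tau$ is bounded. Hence $\tau$ ranges over all of $[0,\infty)$. By symmetry,

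$$\varphi(x+y)\le\chi(x)+\chi(y)\ \text{ for all }x,y\quad\Longrightarrow\quad\langle\varphi,b_\tau\rangle\le\langle\chi,\rho_\tau f_\tau\rangle. \tag{3.5}$$

**Lemma 3.1.** *If $\varphi\ge0$ is non-increasing and $\langle\varphi,f\rangle<\infty$, then*

$$\int_0^\infty\langle\varphi,\rho_\tau f_\tau\rangle\,d\tau\le2\langle\varphi,f\rangle.$$

*If also $\rho_\tau\ge1/2$ on the support of $\varphi$ for all $\tau$, then $\langle\varphi,f_\tau\rangle\le e^{-\tau/4}\langle\varphi,f\rangle$.*

*Proof.* By truncation we may assume that $\varphi$ is bounded. Then (3.5) with $\chi=\varphi/2$ gives $\frac d{d\tau}\langle\varphi,f_\tau\rangle\le-\frac12\langle\varphi,\rho_\tau f_\tau\rangle$, and both claims follow. ∎

### 3.2. A class of concentrated states

Define a weight $\omega$ on $\Omega$ according to the position of $u=\operatorname{Re}x$.

| Interval containing $u$ | $\omega(x)$ |
|---|---|
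| $I_1=(0,\,2/5)$ | $\beta^{13}$ |
| $I_2=[2/5,\,3/5)$ | $\beta^{10}$ |
| $I_3=[3/5,\,1+3\ell/4]$ | $\beta^2\lvert x-1\rvert^2$ |
| $I_4=(1+3\ell/4,\,5/4]$ | $\beta^{11}$ |
| $I_5=(5/4,\,2+\ell]$ | $\beta^3$ |
| $I_6=(2+\ell,\,\infty)$ | $\beta^{12}u^2$ |

For complex $x$, "$x\in I_j$" means $x\in\Omega$ and $u\in I_j$. Note that $\beta^2|x-1|^2\le\omega\le C\beta^{13}m$ on $\Omega$, and that $\omega\ge cm$ when $|x-1|\ge1/(4\beta)$.

Let $\mathcal T$ be the set of holomorphic functions $\varphi$ on $\Omega$ with $|\varphi|\le\omega$. For a signed measure $h$, set

$$\|h\|=\sup_{\varphi\in\mathcal T}|\langle\varphi,h\rangle|.$$

Every $\varphi\in\mathcal T$ vanishes to second order at $1$, so $\|\delta_1\|=0$. Let $\mathcal G$ be the set of $f\in\mathcal X$ such that

$$\mathcal M_0(f)=\mathcal M_1(f)=1,\qquad\|f\|\le r,\qquad\int_{(0,1/2)}x^{-2\beta}f(dx)\le\varepsilon.$$

Weak convergence will mean convergence against bounded continuous functions on $(0,\infty)$.

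**Lemma 3.2.** *The set $\mathcal G$ is complete for the distance $\|f-f'\|$, and convergence for this distance implies weak convergence. Every $f\in\mathcal G$ satisfies*

$$\beta^2\langle(x-1)^2,f\rangle\le r, \tag{3.6}$$

$$\int_{x<1-1/\beta}w\,df\le C\beta^{-4},\qquad\langle w,f\rangle\le C, \tag{3.7}$$

$$\int_{x>1+1/\beta}wE_\tau\,df\le C\beta^{-5}\varepsilon\qquad\text{for }\tau\ge\beta/2. \tag{3.8}$$

*Proof.* Inequality (3.6) holds because $\beta^2(x-1)^2\in\mathcal T$.

It follows that $\mathcal M_{-2\beta}+\mathcal M_2$ is bounded on $\mathcal G$. If $\varphi\in\mathcal T$ and $p>0$, then $\varphi e^{-px}$ is a bounded element of $\mathcal T$. Thus $\|\cdot\|$ is a supremum over bounded continuous functions, and it is weakly lower semicontinuous. Consequently $\mathcal G$ is weakly compact. The functions $(x-1)^2e^{-px}\in\mathcal T$ separate probability measures. These facts give the first two assertions.

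For (3.7), take $\varphi_1=(x-1)^2/(1+(2x)^\beta)$. Since $\operatorname{Re}x^\beta>0$ on $\Omega$,

$$|\varphi_1|\le|x-1|^2\min(1,|2x|^{-\beta})\le C\beta^{-10}\omega.$$

Therefore $\langle\varphi_1,f\rangle\le C\beta^{-4}\varepsilon$. On $[1/2,9/10]$ we have $\varphi_1\ge c\varepsilon w$, which bounds the contribution of this interval. The interval $(0,1/2)$ contributes at most $C\varepsilon$. By (3.6), the interval $(9/10,1-1/\beta)$ contributes at most $Cr(10/9)^\beta$. Finally, $w\le C$ on $[1-1/\beta,\infty)$.

For (3.8), take

$$\varphi_2=\beta^2(x-1)^2(1+x)^\alpha x^{-\beta}\exp(-c_0\beta x^{-\beta}/2).$$

On $\Omega$ we have $\operatorname{Re}x^{-\beta}\ge\frac12|x^{-\beta}|$. On $I_1\cup I_2\cup I_3$ we have $|x^{-\beta}|\ge c\beta^{-3/4}$, so $\varphi_2/\omega$ is negligible there. It is also negligible on $I_5\cup I_6$, where $|(1+x)^\alpha x^{-\beta}|\le C(4/5)^\beta$. On $I_4$, $|\varphi_2|\le C\beta^2|x-1|^2u^{-\beta}\le C$.

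Hence $|\varphi_2|\le C\beta^{-11}\omega$ and $\langle\varphi_2,f\rangle\le C\beta^{-5}\varepsilon$. By (3.4), $wE_\tau\le C\varphi_2$ for $x>1+1/\beta$ and $\tau\ge\beta/2$. This proves (3.8). ∎

### 3.3. Moment estimates

In the rest of this section, $f\in\mathcal G$, $0\le\tau\le T$, and $N_\tau=\mathcal M_0(f_\tau)$. We set

$$J_1=[1-\beta^{-4},1+\beta^{-4}],\qquad J_2=[7/4,\,2+2/\beta],\qquad J=J_1\cup J_2.$$

By (3.6) and (3.4),

$$f(J_1^c)\le\beta^6r,\qquad\rho_\tau=1+O(\beta^{-3})\ \text{ on }J_1. \tag{3.9}$$

We also use repeatedly that $m\,(a+\rho_\tau)\le Cw$.

**Lemma 3.3.** *The following estimates hold.*

*(i) $\langle w,f^n_\tau\rangle\le C\varepsilon$.*

*(ii) $N_\tau=\frac12+\frac12\langle E_\tau,f\rangle+O(T\varepsilon)$. In particular, $|N_T-\frac12|\le Cr$.*

*(iii) $M_\tau\ge c(e^{-\tau}+\varepsilon)$.*

*(iv) $\langle(x-2)^2,f_T\rangle\le Cr$.*

*Proof.* The function $w$ is non-increasing and $w(2x)\le C\varepsilon w(x)$. Hence

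$$w(x+y)\le w(2\min(x,y))\le C\varepsilon\,(w(x)+w(y)).$$

Part (i) now follows from (3.5), Lemma 3.1 and (3.7). It implies that, for $0\le\chi\le m$,

$$\int_0^\tau\langle\chi,\rho_\sigma f_\sigma\rangle\,d\sigma=\langle\chi(1-E_\tau),f\rangle+O(T\varepsilon). \tag{3.10}$$

Since $\frac d{d\tau}N_\tau=-\frac12\langle\rho_\tau,f_\tau\rangle$, the choice $\chi=1$ gives the identity in (ii). For $x\le1+1/\beta$ we have $\rho_\tau\ge1/3$, so $\langle E_T,f\rangle\le e^{-T/3}+r$. This completes (ii).

By (3.9), $M_\tau\ge ce^{-\tau}$. Jensen's inequality and conservation of mass give

$$M_\tau\ge c\langle x^{-\beta},f_\tau\rangle\ge cN_\tau^{1+\beta}.$$

Since $N_\tau\ge\frac12-CT\varepsilon$, we obtain (iii).

Finally, $(x+y)^2\le2x^2+2y^2$ and (3.5) give $\frac d{d\tau}\langle x^2,f_\tau\rangle\le\langle x^2,\rho_\tau f_\tau\rangle$. By (3.10) and (3.6), $\langle x^2,f_T\rangle\le2+Cr$. Therefore

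$$\langle(x-2)^2,f_T\rangle=\langle x^2,f_T\rangle-4+4N_T\le Cr.\qquad∎$$

### 3.4. Collision partners

The next lemma says that collision partners first have volume close to $1$, and later belong to $J_2$.

**Lemma 3.4.** *The following estimates hold.*

*(i) $\int_{J^c}m\,d\gamma_\tau\le C\beta^{-4}$ for $0\le\tau\le T$.*

*(ii) $\gamma_\tau(J_2)$ is negligible for $\tau\le\beta/2$, and $\gamma_\tau(J_1)\le C\beta^{-4}$ for $3\beta\le\tau\le T$.*

*(iii) $\langle(y-1)^2,\gamma_\tau\rangle$ is negligible for $(5/9)^\beta\le\tau\le\beta/2$.*

*Proof.* For (i), we show that the integral of $w$ against $f_\tau$ over $J^c$ is at most $C\beta^{-4}M_\tau$. We use Lemma 3.3(iii) throughout.

*Old particles with $x<1-1/\beta$.* Here $\rho_\tau\ge2$, so (3.7) bounds their contribution by $C\beta^{-4}e^{-2\tau}$.

*The other old particles outside $J_1$.* For $\tau\le\beta/2$ they contribute at most $C\beta^6r$. This is negligible compared with $M_\tau\ge ce^{-\beta/2}$, because $e^{1/2}<2$. For $\tau\ge\beta/2$, those with $x\le1+1/\beta$ contribute at most $C\beta^6re^{-\beta/6}\le\beta^{-4}\varepsilon$. The rest are covered by (3.8).

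*New particles below $7/4$.* One of the parents has volume below $7/8$. Apply (3.5) and Lemma 3.1 with $\chi=C\varepsilon w\mathbf 1_{(0,7/8)}$. By (3.7), the contribution is at most $C\beta^{-4}\varepsilon$.

*New particles above $2+2/\beta$.* One of the parents has volume above $1+1/\beta$. By (3.5), (3.10) and (3.6), the number of such births is at most $r+CT\varepsilon$. Since $w\le C\varepsilon$ at these volumes, the contribution is at most $Cr\varepsilon$.

This proves (i).

For $\tau\le\beta/2$ we have $\int_{J_2}a\,df_\tau\le C\varepsilon$, which is negligible compared with $M_\tau$. For $\tau\ge3\beta$, the old particles in $J_1$ contribute at most $Ce^{-\tau/3}\le Ce^{-\beta}\le\beta^{-4}\varepsilon$ to $M_\tau$. The new ones in $J_1$ were estimated above. This proves (ii).

Finally, (3.4) gives $aE_\tau\le C(1+1/\tau)$ on $[1/2,\infty)$. By the definition of $\mathcal G$, (3.6) and Lemma 3.3,

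$$\langle(y-1)^2,\gamma_\tau\rangle\le Ce^\tau\big(r(1+1/\tau)+\varepsilon\big).$$

On the interval in (iii), this is at most $Cr\big((9/5)^\beta+e^{\beta/2}\big)$, which is negligible. ∎

## 4. Existence of an attracting cycle

For $f\in\mathcal G$, define

$$\Lambda(f)=1/N_T,\qquad\mathcal Rf=\mathcal S_{\Lambda(f)}f_T.$$

Thus $\mathcal Rf$ is a probability measure with mean one. By Lemma 3.3(ii), $|\Lambda(f)-2|\le Cr$.

**Theorem 4.1.** *For large $\beta$, the map $\mathcal R$ sends $\mathcal G$ into itself. Moreover, for $f,f'\in\mathcal G$,*

$$\|\mathcal Rf-\mathcal Rf'\|\le\tfrac23\|f-f'\|,\qquad|\Lambda(f)-\Lambda(f')|\le C\beta^{14}\|f-f'\|.$$

The proof is by duality and requires three lemmas.

### 4.1. The dual equation

Fix $f,f'\in\mathcal G$, and use primes for the quantities associated with $f'$. Set

$$h_\tau=f_\tau-f'_\tau,\qquad\bar\gamma_\tau=\tfrac12(\gamma_\tau+\gamma'_\tau),\qquad\bar\rho_\tau=\tfrac12(\rho_\tau+\rho'_\tau).$$

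Omitting $\tau$, we have the identity

$$M\gamma\otimes\gamma-M'\gamma'\otimes\gamma'=(ah)\otimes\gamma+\gamma'\otimes(ah)-\langle a,h\rangle\,\gamma'\otimes\gamma.$$

Subtracting the two equations (3.3) therefore gives

$$\frac d{d\tau}\langle\chi,h_\tau\rangle=\langle a\mathcal A_\tau\chi-\bar\rho_\tau\chi,\,h_\tau\rangle, \tag{4.1}$$

where

$$\mathcal A_\tau\chi(x)=\int q(x,y)\chi(x+y)\,\bar\gamma_\tau(dy)-\frac12\iint q(y,y')\chi(y+y')\,\gamma_\tau(dy)\gamma'_\tau(dy')+\mathcal B_\tau\chi(x),$$

$$\mathcal B_\tau\chi(x)=-\int q(x,y)\chi(y)\,\bar\gamma_\tau(dy)+\frac12\iint q(y,y')\big[\chi(y)+\chi(y')\big]\gamma_\tau(dy)\gamma'_\tau(dy').$$

These formulas make sense for $x\in\Omega$, because $\Omega+(0,\infty)\subset\Omega$. The term $\mathcal B_\tau\chi$ vanishes if $q$ is replaced by $1$. Hence (3.1) gives

$$|\mathcal B_\tau\chi(x)|\le C\int\min(1,|y-1|)\,|\chi(y)|\,\bar\gamma_\tau(dy). \tag{4.2}$$

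Let $J'=(J+J)\cup J_2$, which is a subset of $[7/4,5]$. By (4.2), the width of $J_1$, and Lemma 3.4(i),

$$|\mathcal A_\tau\chi(x)|\le C\int_J|\chi(x+y)|\,\bar\gamma_\tau(dy)+C\sup_{J'}|\chi|+C\beta^{-4}m(x)\sup_\Omega\frac{|\chi|}m. \tag{4.3}$$

Lemma 3.4(i) also shows that $\int q(u,y)\bar\gamma_\tau(dy)\ge c$. By (3.1) and (3.2), it follows that $c|a|\le\operatorname{Re}\bar\rho_\tau\le|\bar\rho_\tau|\le C|a|$ on $\Omega$. The function $\bar E_{\tau,\sigma}=\exp(-\int_\tau^\sigma\bar\rho_s\,ds)$ therefore satisfies

$$|\bar E_{\tau,\sigma}|\le e^{-c(\sigma-\tau)|a|},\qquad\int_\tau^T|a\bar E_{\tau,\sigma}|\,d\sigma\le C\min(1,T|a|). \tag{4.4}$$

**Lemma 4.2.** *Let $\psi$ be holomorphic on $\Omega$. Assume that $|\psi|\le C\beta^{13}m$ on $\Omega$ and that $|\psi|\le C\beta^{12}m$ for $u\ge17/20$. Then the equation*

$$v_\tau=\bar E_{\tau,T}\,\psi+\int_\tau^Ta\bar E_{\tau,\sigma}\,\mathcal A_\sigma v_\sigma\,d\sigma,\qquad0\le\tau\le T, \tag{4.5}$$

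*has a solution which is holomorphic on $\Omega$ and satisfies*

$$|v_\tau|\le C\beta^{13}m,\qquad|\mathcal A_\tau v_\tau|\le C\beta^{12}m,\qquad v_\tau=\psi+O(\beta^{-\infty})\,m\ \text{ for }u\ge5/4. \tag{4.6}$$

*Moreover, $\langle\psi,h_T\rangle=\langle v_0,h_0\rangle$.*

*Proof.* Consider families $v=(v_\tau)$ that are measurable in $\tau$ and holomorphic in $x$. Let $S_1,S_2,S_3$ be the suprema of $|v_\tau|/m$, over $\tau$ and over the regions $\{u\ge5/4\}$, $\{u\ge17/20\}$ and $\Omega$ respectively. Denote the integral in (4.5) by $\mathcal Kv$.

If $y\in J$, then $u+y\ge17/20$ for every $x\in\Omega$, and $u+y\ge5/4$ when $u\ge17/20$. Also $|a|\le C(4/5)^\beta$ for $u\ge5/4$. Thus (4.3) and (4.4) give

$$S_1(\mathcal Kv)\le CT(4/5)^\beta S_3,\qquad S_2(\mathcal Kv)\le C(S_1+\beta^{-4}S_3),\qquad S_3(\mathcal Kv)\le C(S_2+\beta^{-4}S_3).$$

So $\mathcal K$ has operator norm at most $C\beta^{-1/2}$ for the norm $\max(S_1,\beta^{-1/2}S_2,\beta^{-1}S_3)$. The Neumann series yields a solution with $S_1\le C\beta^{12}$ and $S_3\le C\beta^{13}$. The second inequality above then gives $S_2\le C\beta^{12}$. Now (4.6) follows from (4.3)–(4.5).

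Define signed measures $e_\tau$ by $\langle\chi,e_\tau\rangle=\langle a\mathcal A_\tau\chi,h_\tau\rangle$. Equation (4.1) gives

$$h_\sigma=\bar E_{0,\sigma}h_0+\int_0^\sigma\bar E_{\tau,\sigma}e_\tau\,d\tau.$$

Using (4.5) and Fubini's theorem, we find

$$\langle v_0,h_0\rangle+\int_0^T\langle v_\tau,e_\tau\rangle\,d\tau=\langle\psi,h_T\rangle+\int_0^T\langle a\mathcal A_\sigma v_\sigma,h_\sigma\rangle\,d\sigma.$$

All integrals converge absolutely, by (4.4) and the boundedness of $\langle w,f_\tau+f'_\tau\rangle$. The two time integrals are equal by the definition of $e_\tau$, which proves the last assertion. ∎

Since $f$ and $f'$ have the same number and mass, we may subtract any affine function from $v_0$. For this we use the following lemma.

**Lemma 4.3.** *Let $Z$ be holomorphic on $\Omega$, and let $p(x)=Z(1)+Z'(1)(x-1)$. If $|Z|\le Am$ on $I_3$, then $|p|\le C\beta Am$ on $\Omega$ and $|Z-p|\le C\beta A\,\omega$ on $I_3$. If $|Z|\le Am$ on all of $\Omega$, then the last bound holds on $\Omega$.*

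*Proof.* The disc $|x-1|\le1/(2\beta)$ is contained in the region $I_3$. Cauchy's estimates give the bound on $p$. They also give $|Z-p|\le CA\beta^2|x-1|^2$ for $|x-1|\le1/(4\beta)$. Outside this smaller disc, use $m\le C\omega$. ∎

### 4.2. Contraction

The following lemma is the central estimate. All errors denoted by $o(1)$ are uniform as $\beta\to\infty$.

**Lemma 4.4.** *Let $\varphi\in\mathcal T$, $\Lambda=\Lambda(f)$ and $\psi(x)=\Lambda\varphi(x/\Lambda)$. Then*

$$|\langle\psi,h_T\rangle|\le\big(\tfrac12+o(1)\big)\|h_0\|.$$

*Proof.* If $u\ge17/20$ then $u/\Lambda\ge2/5$, so Lemma 4.2 applies to $\psi$. We estimate $v_0$ in each of the six regions, using $\Lambda=2+O(r)$.

First note that $J'/\Lambda\subset I_3\cup I_5$, so $|v_\sigma|\le C\beta^3$ on $J'$ by (4.6). Hence (4.3) gives

$$|\mathcal A_\sigma v_\sigma(x)|\le C\beta^9+C\int_J|v_\sigma(x+y)|\,\bar\gamma_\sigma(dy)\qquad\text{for }u\le5/4. \tag{4.7}$$

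Also, $|a|\ge c\beta^{-3/4}$ on $I_1\cup I_2\cup I_3$. The term $\bar E_{0,T}\psi$ is therefore negligible in these three regions.

*Region $I_1$.* By (4.4) and (4.6), $|v_0|\le C\beta^{12}=o(1)\,\omega$.

*Region $I_2$.* Here $|a|\ge c(5/3)^\beta$, so times $\sigma\ge1$ make a negligible contribution to (4.5). For $\sigma\le1$, $\bar\gamma_\sigma(J_2)$ is negligible by Lemma 3.4(ii). If $y\in J_1$, then $u+y\ge5/4$ and $(x+y)/\Lambda\in I_3$, so $|v_\sigma(x+y)|\le C\beta^2$. Thus (4.7) gives $|v_0|\le C\beta^9=o(1)\,\omega$.

*Region $I_3$.* We claim that

$$v_0(x)=2\varphi\Big(\frac{x+1}2\Big)+O(\beta^{-\infty}). \tag{4.8}$$

Let $W=[(5/9)^\beta,\beta/2]$. Since $c\beta^{-3/4}\le|a|\le C(5/3)^\beta$, (4.4) gives

$$\int_{[0,T]\setminus W}|a\bar E_{0,\sigma}|\,d\sigma\le C(25/27)^\beta+Ce^{-c\beta^{1/4}},$$

which is negligible.

Now take $\sigma\in W$. If $|y-1|\le1/4$, then $u+y\ge5/4$. Moreover, the segment from $(x+y)/\Lambda$ to $(x+1)/2$ stays at distance at least $c/\beta$ from $\partial\Omega$. So (3.1), (4.6) and Cauchy's estimate yield

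$$\Big|q(x,y)v_\sigma(x+y)-2\varphi\Big(\frac{x+1}2\Big)\Big|\le C\beta^{14}|y-1|+O(\beta^{-\infty}).$$

If $|y-1|>1/4$, the left-hand side is at most $C\beta^{13}(y-1)^2$. In the same way, since $\varphi(1)=0$,

$$|q(y,y')v_\sigma(y+y')|\le C\beta^{14}\big(|y-1|+|y'-1|+|y-1|^2+|y'-1|^2\big)+O(\beta^{-\infty}).$$

Lemma 3.4(iii), together with (3.1) and (4.2), now shows that

$$\mathcal A_\sigma v_\sigma(x)=2\varphi\Big(\frac{x+1}2\Big)+O(\beta^{-\infty}),\qquad\bar\rho_\sigma=a\,\big(1+O(\beta^{-\infty})\big).$$

Since $\int_0^T\bar\rho_\sigma\bar E_{0,\sigma}\,d\sigma=1-\bar E_{0,T}$, this proves (4.8). Finally, $(x+1)/2\in I_3$, and therefore

$$\Big|2\varphi\Big(\frac{x+1}2\Big)\Big|\le\frac{\beta^2|x-1|^2}2=\frac{\omega(x)}2. \tag{4.9}$$

*Region $I_4$.* Here $x/\Lambda\in I_2\cup I_3$, so $|\psi(x)|\le C\beta^{10}$. We examine the partners $y\in J$ in (4.7).

- If $y\in J_2$, then $(x+y)/\Lambda\in I_5$ and $|v_\sigma(x+y)|\le C\beta^3$.
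- If $y\in J_1$ and $u\le1+5\ell/4$, then $(x+y)/\Lambda\in I_3$ and $|v_\sigma(x+y)|\le C\beta^2$.
- If $y\in J_1$ and $u>1+5\ell/4$, then $(x+y)/\Lambda\in I_3\cup I_4$ and $|v_\sigma(x+y)|\le C\beta^{11}$.

In the last case $|a(x)|\le C\beta^{-5/4}$, so Lemma 3.4(ii) and (4.4) give

$$\int_0^T|a\bar E_{0,\sigma}|\,\bar\gamma_\sigma(J_1)\,d\sigma\le3\beta|a|+C\beta^{-4}\le C\beta^{-1/4}.$$

In all cases, $|v_0|\le C\beta^{11-1/4}=o(1)\,\omega$.

*Region $I_5$.* Here $x/\Lambda\in I_3$, so (4.6) gives $|v_0|\le C\beta^2=o(1)\,\omega$.

*Region $I_6$.* If $x/\Lambda\in I_6$, then $|\psi|\le\omega/\Lambda$. Otherwise $x/\Lambda\in I_3\cup I_4\cup I_5$ and $|\psi|\le C\beta^{11}$. In both cases, (4.6) gives $|v_0|\le(\frac12+o(1))\,\omega$.

Now apply Lemma 4.3 to $Z=v_0-2\varphi(\frac{x+1}2)$, which is negligible on $I_3$ by (4.8). Together with (4.9) and the bounds in the other regions, it provides an affine function $p$ such that

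$$|v_0-p|\le\big(\tfrac12+o(1)\big)\,\omega\qquad\text{on }\Omega.$$

Since $\langle\psi,h_T\rangle=\langle v_0-p,h_0\rangle$, the lemma follows. ∎

*Proof of Theorem 4.1.* Apply Lemma 4.2 with $\psi=1$, and then Lemma 4.3 with $Z=v_0$. This gives $|N_T-N'_T|\le C\beta^{14}\|h_0\|$, and hence the estimate on $\Lambda$.

Next let $\varphi\in\mathcal T$, and write $\Lambda=\Lambda(f)$ and $\Lambda'=\Lambda(f')$. With $\psi$ as in Lemma 4.4,

$$\langle\varphi,\mathcal Rf-\mathcal Rf'\rangle=\langle\psi,h_T\rangle+\int_{\Lambda'}^{\Lambda}\Big\langle\varphi(x/s)-\frac xs\varphi'(x/s),\,f'_T\Big\rangle\,ds.$$

For real $x>0$, Cauchy's estimate gives

$$|\varphi(x)|+|x\varphi'(x)|\le C\beta^{15}\big(|x-1|+|x-1|^2\big).$$

By Lemma 3.3(iv), the integrand in $s$ is therefore at most $C\beta^{15}r^{1/2}$, which is negligible. Lemma 4.4 and the estimate on $\Lambda$ now yield the contraction factor $2/3$.

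It remains to prove that $\mathcal G$ is invariant. Consider first $f=\delta_1$, which belongs to $\mathcal G$. Then $f_T$ is carried by the positive integers, and $f_T(\{1\})=e^{-T}$. A birth of volume at least $3$ has a parent of volume at least $2$. A birth of volume at least $5$ has a parent of volume at least $3$. Thus (3.4), (3.5) and $N_\tau\le1$ give

$$f_T(\{3,4\})\le CT\varepsilon,\qquad\int_{x\ge5}x^2f_T(dx)\le CT3^{-\beta}.$$

The points $3/\Lambda(\delta_1)$ and $4/\Lambda(\delta_1)$ lie in $I_5$. Consequently,

$$\|\mathcal R\delta_1\|\le\langle\omega,\mathcal R\delta_1\rangle\le C\big(\beta^{13}e^{-T}+\beta^2r^2+\beta^3T\varepsilon+\beta^{12}T3^{-\beta}\big)\le C\beta^5\varepsilon\le\frac r3.$$

For general $f\in\mathcal G$, it follows that $\|\mathcal Rf\|\le\frac23\|f-\delta_1\|+\frac r3\le r$.

Finally, $\rho_\tau\ge1/2$ on $(0,\Lambda/2]$, and $\mathcal M_{-2\beta}(f)\le\varepsilon+4^\beta$. Lemma 3.1 gives

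$$\int_{(0,1/2)}x^{-2\beta}\,d\mathcal Rf=\Lambda^{1+2\beta}\int_{(0,\Lambda/2)}x^{-2\beta}\,df_T\le C\,16^\beta e^{-T/4}\le\varepsilon.$$

Hence $\mathcal Rf\in\mathcal G$. ∎

### 4.3. Convergence

For $f\in\mathcal G$, let $\vartheta(f)>0$ be the physical time corresponding to $\tau=T$. We first record a continuity property.

**Lemma 4.5.** *If $f^{(n)}\to f$ weakly in $\mathcal G$, then $U_tf^{(n)}\to U_tf$ weakly, locally uniformly in $t$, and $\vartheta(f^{(n)})\to\vartheta(f)$.*

*Proof.* On bounded time intervals, the solutions have uniformly bounded moments of orders $-2\beta$ and $2$. They are also uniformly Lipschitz in time for the total variation norm. Hence they form a relatively compact family.

We have $w=o(x^{-2\beta}+x^2)$ both at zero and at infinity. So every limit solves (1.1), and equals $U_tf$ by uniqueness. For the same reason, $\langle a,U_tf^{(n)}\rangle$ converges locally uniformly to $\langle a,U_tf\rangle>0$. This gives the convergence of $\vartheta$. ∎

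We can now prove the main result.

*Proof of Theorem 2.3.* By Lemma 3.2 and Theorem 4.1, $\mathcal R$ has a unique fixed point $f^*\in\mathcal G$. Set

$$\Lambda=\Lambda(f^*),\qquad t_*=\frac{\vartheta(f^*)}{\Lambda^\lambda-1}.$$

Then $|\Lambda-2|\le Cr\le\beta^72^{-\beta}$. For $n\in\mathbb Z$, define

$$g^*_t=\mathcal S_{\Lambda^{-n}}\,U_{\Lambda^{-n\lambda}t-t_*}f^*,\qquad\Lambda^{n\lambda}t_*\le t\le\Lambda^{(n+1)\lambda}t_*.$$

The pieces agree at their endpoints because $\mathcal S_\Lambda U_{\vartheta(f^*)}f^*=f^*$. They form a solution of unit mass satisfying (i).

For (ii), we evaluate along $f^*_\tau$ the identity

$$\mathcal M_0\mathcal M_2-1=N_\tau\big\langle(x-1/N_\tau)^2,f^*_\tau\big\rangle.$$

At $\tau=0$, this quantity is at most $r<2^{-\beta/2}$ by (3.6). At $\tau=1$, Lemma 3.3(ii) and (3.9) give

$$N_1=\tfrac12(1+e^{-1})+o(1),\qquad f^*_1(J_1)\ge e^{-1}-o(1).$$

The quantity is then at least $N_1e^{-1}(1/N_1-1)^2-o(1)$, which exceeds $1/20$. This proves (ii).

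Now let $g^{in}$ satisfy (2.2). Set $s_0=1/\mathcal M_0(g^{in})$ and $f^{(0)}=\mathcal S_{s_0}g^{in}$. Since $|x-1|\le|x^{-\beta}-x|$, condition (2.2) gives

$$|s_0-1|\le3^{-\beta/2},\qquad\langle(x-1)^2,f^{(0)}\rangle+\int_{(0,1/2)}x^{-2\beta}\,df^{(0)}\le C3^{-\beta}.$$

On the positive real axis, $\omega\le C\beta^{13}(x-1)^2$. Hence $f^{(0)}\in\mathcal G$.

Define $f^{(n)}=\mathcal R^nf^{(0)}$, $t_0=0$, and

$$s_{n+1}=s_n\Lambda(f^{(n)}),\qquad t_{n+1}=t_n+s_n^\lambda\,\vartheta(f^{(n)}).$$

Homogeneity and uniqueness give

$$\mathcal S_{s_n}\,g_{t_n+s_n^\lambda t}=U_tf^{(n)},\qquad t\ge0.$$

By Theorem 4.1, $f^{(n)}\to f^*$ and $\Lambda(f^{(n)})\to\Lambda$ geometrically fast. Thus $s_n\Lambda^{-n}$ tends to some $s_\infty\in(0,\infty)$. By Lemma 4.5,

$$\frac{t_n}{s_n^\lambda}=\sum_{j<n}\Big(\frac{s_j}{s_n}\Big)^\lambda\vartheta(f^{(j)})\longrightarrow t_*.$$

For $t\in[t_n,t_{n+1}]$, put $t'=t/s_n^\lambda$. Then

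$$\mathcal S_{t^{1/\lambda}}g_t=\mathcal S_{(t')^{1/\lambda}}\,U_{t'-t_n/s_n^\lambda}f^{(n)}.$$

By Lemma 4.5, the difference between this measure and $P_{\log t'}$ tends weakly to zero as $t\to\infty$. Moreover,

$$\log t'=\log t-n\lambda\log\Lambda-\lambda\log s_\infty+o(1).$$

Since $P$ is continuous and periodic, (iii) follows for bounded $\varphi$, with $\theta_0=-\lambda\log s_\infty$. The uniform bound on second moments extends it to $|\varphi|\le C(1+x)$.

Finally, suppose that $\mathcal S_{s(t)}g_t$ converges vaguely to some $F\ne0$. Fix $\theta$, and choose times $\hat t_j\to\infty$ such that $\theta_0+\log\hat t_j$ equals $\theta$ modulo the period. By (iii), the mass distributions of $\mathcal S_{\hat t_j^{1/\lambda}}g_{\hat t_j}$ converge weakly to that of $P_\theta$.

If $s(\hat t_j)/\hat t_j^{1/\lambda}$ tended to $0$ or $\infty$ along a subsequence, we would have $F=0$. So this ratio has a positive finite limit point, and $F$ is a dilation of $P_\theta$. This holds for every $\theta$, which contradicts (ii). Part (iv) follows, and the proof is complete. ∎

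## References

[1] J. Banasiak, W. Lamb and Ph. Laurençot, *Analytic Methods for Coagulation-Fragmentation Models*, CRC Press, 2019.

[2] P. K. Barik, A. K. Giri and Ph. Laurençot, Mass-conserving solutions to the Smoluchowski coagulation equation with singular kernel, arXiv preprint (2018); *Proc. Roy. Soc. Edinburgh Sect. A* 150 (2020).

[3] M. Bonacini, B. Niethammer and J. J. L. Velázquez, Solutions with peaks for a coagulation-fragmentation equation. Part II: aggregation in peaks, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 38 (2021).

[4] J. A. Cañizo and S. Throm, The scaling hypothesis for Smoluchowski's coagulation equation with bounded perturbations of the constant kernel, *J. Differential Equations* 270 (2021).

[5] J. M. C. Clark and V. Katsouros, Stably coalescent stochastic froths, *Adv. in Appl. Probab.* 31 (1999).

[6] P. G. J. van Dongen and M. H. Ernst, Scaling solutions of Smoluchowski's coagulation equation, *J. Stat. Phys.* 50 (1988).

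[7] M. Escobedo, S. Mischler and M. Rodriguez Ricard, On self-similarity and stationary problem for fragmentation and coagulation models, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 22 (2005).

[8] N. Fournier and Ph. Laurençot, Existence of self-similar solutions to Smoluchowski's coagulation equation, *Comm. Math. Phys.* 256 (2005).

[9] M. Herrmann, B. Niethammer and J. J. L. Velázquez, Instabilities and oscillations in coagulation equations with kernels of homogeneity one, *Quart. Appl. Math.* 75 (2017).

[10] P. C. Kapur, Kinetics of granulation by non-random coalescence mechanism, *Chem. Eng. Sci.* 27 (1972).

[11] Ph. Laurençot, Uniqueness of mass-conserving self-similar solutions to Smoluchowski's coagulation equation with inverse power law kernels, *J. Stat. Phys.* 171 (2018).

[12] Ph. Laurençot, B. Niethammer and J. J. L. Velázquez, Oscillatory dynamics in Smoluchowski's coagulation equation with diagonal kernel, *Kinet. Relat. Models* 11 (2018).

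[13] F. Leyvraz, Scaling theory and exactly solved models in the kinetics of irreversible aggregation, *Phys. Rep.* 383 (2003).

[14] G. Menon and R. L. Pego, Approach to self-similarity in Smoluchowski's coagulation equations, *Comm. Pure Appl. Math.* 57 (2004).

[15] J. R. Norris, Smoluchowski's coagulation equation: uniqueness, nonuniqueness and a hydrodynamic limit for the stochastic coalescent, *Ann. Appl. Probab.* 9 (1999).

[16] M. Smoluchowski, Versuch einer mathematischen Theorie der Koagulationskinetik kolloider Lösungen, *Z. Phys. Chem.* 92 (1917).

[17] V. M. Zolotarev, Ideal metrics in the problem of approximating distributions of sums of independent random variables, *Theory Probab. Appl.* 22 (1977).
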